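\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\QQ{\mathbf{Q}}\def\ZZ{\mathbf{Z}}\def\FF{\mathbf{F}}\def\AA{\mathbf{A}}
\def\cO{\mathcal{O}}\def\cR{\mathcal{R}}\def\cG{\mathcal{G}}\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}\def\cI{\mathcal{I}}\def\sL{\mathscr{L}}\def\TT{\mathbb{T}}
\def\rH{\mathrm{H}}\def\rU{\mathrm{U}}\def\fs{\mathfrak{s}}\def\fz{\mathfrak{z}}
\def\bp{\mathbf{p}}\def\bq{\mathbf{q}}\def\bQ{\mathsf{Q}}\def\be{\mathbf{e}}
\def\Sel{\operatorname{Sel}}\def\Hom{\operatorname{Hom}}\def\Gal{\operatorname{Gal}}
\def\Nm{\operatorname{Nm}}\def\tr{\operatorname{tr}}\def\Ind{\operatorname{Ind}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Fr{\mathrm{Fr}}\def\pr{\mathrm{pr}}
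\def\ad{\mathrm{ad}^0}\def\diag{\mathrm{diag}}\def\ur{\mathrm{ur}}

\begin{document}
\title[Heegner cycles]{Non-vanishing of Heegner cycles over Shimura curves and Selmer groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of level $\Gamma_0(N)$ and arbitrary even weight, and let $K$ be an imaginary quadratic field satisfying the generalized Heegner hypothesis. For every place $\lambda\nmid ND_K$ we prove that if the $\lambda$-adic Bloch--Kato Selmer group of $f$ over $K$ has dimension one, then the Abel--Jacobi image of the Heegner cycle spans it. This converse to the Gross--Zagier--Kolyvagin theorem requires no ordinarity, no inequality between the prime and the weight, and no hypothesis on the residual representation. In place of an Iwasawa main conjecture, the proof uses a finite slope family of theta series on $\rU(2,2)$.
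\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bertolini and Darmon \cite{BD} showed that the reduction of a Heegner point at a level raising prime computes a toric period on a definite quaternion algebra. Wei Zhang \cite{Zh} combined this with the main conjecture of Skinner--Urban \cite{SU2} to prove Kolyvagin's conjecture, and hence a converse to the Gross--Zagier--Kolyvagin theorem, for many forms of weight two. Skinner \cite{Sk} found another approach to the converse. Haining Wang \cite{Wa} extended the rank one part of Zhang's argument to the Heegner cycles of Nekov\'a\v{r} \cite{Ne} and Besser \cite{Be}. He proved that the Heegner cycle class of a newform of weight $k$ is non-zero modulo $\lambda$ when the residual Selmer group has dimension one. His theorem assumes that the form is ordinary at the prime $l$ below $\lambda$, that $l>k+1$, and that the residual representation satisfies a list $(\mathrm{CR}^\star)$ of irreducibility and ramification conditions.

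Later results in higher weight keep conditions of this kind. Longo--Pati--Vigni \cite{LPV} deduce Kolyvagin's conjecture from Wang's theorem, again for ordinary $l>k+1$. Longo--Vigni \cite{LV} treat ordinary primes with $k\equiv2\bmod 2(l-1)$. Da Ronche \cite{DR} treats non-ordinary primes $l>k+1$ that split in $K$, for square-free level, under hypotheses of large image and residual ramification. More is known in weight two; see \cite{Sw,BCGS,LZ}. In particular OpenAI \cite{OA} has announced the converse for all elliptic curves over $\QQ$ at all primes; see the notes of Burungale--Tian \cite{BT}.

In this article we prove the rank one converse in every even weight, without any of these conditions.

\subsection{Main results}
Let $f\in S_k^{\mathrm{new}}(\Gamma_0(N))$ be a newform of even weight $k\ge2$. Let $K$ be an imaginary quadratic field whose discriminant $-D_K$ is prime to $N$. Write $N=N^+N^-$, where the primes dividing $N^+$ split in $K$ and those dividing $N^-$ are inert. We assume
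\begin{equation*}\tag{Heeg}
N^-\text{ is a product of an even number of distinct primes.}
\end{equation*}
Let $\lambda\mid l$ be a place of the Hecke field of $f$. Let $V=V_{f,\lambda}$ be the twist of the $\lambda$-adic representation of $f$ with cyclotomic determinant, and let $\Sel(K,V)$ be its Bloch--Kato Selmer group. The Heegner cycle of conductor one lies on the Kuga--Sato variety over the Shimura curve of discriminant $N^-$ and level $N^+$. Its Abel--Jacobi image, corestricted to $K$, is the \emph{Heegner cycle class}
\[
\kappa\in\Sel(K,V)
\]
of \cite[\S3.1]{Wa}.

\begin{thm}\label{main}
Assume $(\mathrm{Heeg})$ and $l\nmid ND_K$. If $\dim\Sel(K,V)=1$, then $\kappa\ne0$.
\end{thm}

The prime $l$ may be split or inert, it may be smaller than the weight, and it may be $2$. The form may have any slope at $l$, and it may have complex multiplication. The residual representation may be reducible. The localization of $\Sel(K,V)$ at $l$ is allowed to vanish.

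\begin{cor}\label{cor}
Suppose that $f$ has root number $-1$, that $l\nmid N$, and that $\dim\Sel(\QQ,V)=1$. Then $\Sel(\QQ,V)$ is spanned by the Abel--Jacobi image of an algebraic cycle defined over $\QQ$. If $k=2$, then moreover $L'(f,1)\neq0$.
\end{cor}

Theorem \ref{main} is a statement in characteristic zero. It gives no bound for the divisibility of $\kappa$ by $\lambda$, so it does not contain the assertion modulo $\lambda$ that \cite{Wa} obtains under stronger hypotheses. We also leave open the finitely many primes $l\mid ND_K$, and Kolyvagin's conjecture in higher rank.

The proof rests on two results, which we state here in abbreviated form. The first is a level raising theorem with exact lifts to characteristic zero.

\begin{thm}[Theorem \ref{lift}]
Suppose $\Sel(K,V)\neq0$. There are newforms $g_n$ of weight $k$ and level $Np_n$ or $Np_np_n'$, with $p_n$ inert and $p_n'$ split in $K$, whose Galois representations converge to $V$ and whose toric periods converge to localizations of Heegner cycle classes of $f$.
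\end{thm}

The second replaces the main conjecture.

\begin{thm}[Theorem \ref{selmer}]
Let $g$ be a newform of level prime to $l$ in the definite case. Under explicit local genericity conditions, a zero $\chi$ of its anticyclotomic $l$-adic $L$-function gives a non-zero Selmer class for $V_g\otimes\chi$.
\end{thm}

Suppose now that $\kappa=0$. The $l$-adic $L$-functions of the $g_n$ converge to a function that vanishes at the trivial character. The limit is not identically zero, because some Heegner class in the anticyclotomic tower is non-zero. So these functions have zeros $\chi_n\to1$. The corresponding Selmer classes converge to a non-zero class in a Selmer group of $V$ with a modified condition at the primes $p_n$. That group is zero when $\dim\Sel(K,V)=1$.

Several ideas come from earlier work. Raising the level to arbitrary depth, lifting to characteristic zero and passing to ultraproducts is the strategy of Sweeting \cite{Sw} in weight two. The use of a second prime to control a deformation problem goes back to Khare--Larsen--Ramakrishna \cite{KLR}. The non-vanishing in the tower follows the method of Cornut--Vatsal \cite{CV} and Chida--Hsieh \cite{CH}. The construction of Selmer classes from non-tempered points of an eigenvariety is due to Skinner--Urban \cite{SU1} and Bella\"iche--Chenevier \cite{BC}. The principle that a theta lift becomes cuspidal when a toric period vanishes is used in \cite{OA}, on $\rU(3,1)$ over a real quadratic field; we use no result of \cite{OA}. We do use Mok's endoscopic classification \cite{Mok}; for the weighted fundamental lemma on which it depends, see \cite{HD}.

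\subsection{Notations and conventions}
We write $k=2r+2$. We fix an isomorphism $\overline\QQ_l\cong\mathbf C$ and a finite extension $E/\QQ_l$, which we enlarge finitely many times. Its ring of integers is $\cO$, and $v(l)=1$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. Class field theory sends uniformizers to geometric Frobenius elements, while $\Fr_q$ is an arithmetic Frobenius element. Complex conjugation is denoted by $c$. We fix a stable lattice $T\subset V$ and write $\rho$ for the action on it. For any newform $g$ of even weight and trivial character, $V_g$ is normalized in the same way as $V$.

Let $K_m$ be the ring class field of conductor $m$. Put $\cG_m=\Gal(K_{l^m}/K)$ and $\cG=\varprojlim\cG_m$. Let $\Delta$ be the torsion subgroup of $\cG$ and let $\Gamma^-=\cG/\Delta\cong\ZZ_l$. We regard characters of $\Gamma^-$ also as characters of $\widehat K^\times$.

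Over a finite extension $F$ of $\QQ_l$, we write $D(\cdot)$ for the $(\varphi,\Gamma)$-module over the Robba ring and $\cR(\delta)$ for the rank one module attached to a character $\delta$ of $F^\times$. Characters of $\QQ_l^\times$ are pulled back to $F^\times$ by the norm.

The following quaternion algebras occur.
\begin{itemize}
\item $B'$ is indefinite of discriminant $N^-$.
\item $B$ is definite. It has discriminant $pN^-$ in \S\S2--3 and $M^-$ in \S4.
\end{itemize}

\section{Heegner cycles over Shimura curves}

\subsection{Heegner cycle classes}
Let $R'\subset B'$ be an Eichler order of level $N^+$ containing $\cO_K=\ZZ\theta+\ZZ$. We identify $R'_l$ with $\mathrm{End}_{\ZZ_l}(\cO_{K,l})$, using coordinates $z=z_1\theta+z_2$ on $K_l$. Let $L_r$ be the $\cO$-module of homogeneous polynomials of degree $2r$ in $z_1,z_2$. The group $\GL_2(\QQ_l)$ acts on $L_r\otimes E$ by $(gP)(z)=\det(g)^rP(g^{-1}z)$, and $v_0=\Nm(z)^r$ spans the invariants of $K_l^\times$. Put
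\[
g_m=\diag(l^m,1),\qquad v_m=l^{mr}g_m^{-1}v_0=\Nm(g_mz)^r\in L_r .
\]
Then $v_m\equiv z_2^{2r}\bmod l^m$. We normalize the Hecke operator $T_q$ to be the plain double coset operator, so that its eigenvalue on $f$ is $q^{-r}a_q(f)$.

Fix a prime $d\ge5$ not dividing $NlD_K$. Let $X$ be the Shimura curve for $B'^\times/\QQ^\times$ whose level is the image of the elements of $\widehat R'^\times$ congruent to $1$ modulo $d$. When $N^-=1$ we do not add the cusps. The curve has a smooth model $\mathfrak X$ over $\ZZ[1/Ndl]$, with a local system $\cL$ attached to $L_r$.

The new vector of $f$ gives a $G_\QQ$-invariant class in $H^1(X_{\overline\QQ},\mathcal Hom(\cL,V))$. Since $H^0$ is Eisenstein, the Leray spectral sequence lifts it uniquely to a Hecke eigenclass on $\mathfrak X$. After scaling we obtain
\[
\fz\in H^1(\mathfrak X,\mathcal Hom(\cL,T)),
\]
invariant under $\widehat R'^\times$, on which $T_q$ (for $q\nmid Ndl$) and $l^rT_l$ act by the eigenvalues of $f$. A point of $X$ over a field $F$, together with an $F$-rational vector in the stalk of $\cL$, gives by pull-back a class in $H^1(F,T)$. By Poincar\'e duality this is the Abel--Jacobi map, up to a non-zero constant.

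Let $\widetilde K=\bigcup_mK_{dl^m}$, and let $x_K$ be the fixed point of $K^\times$ in the upper half plane. For $t\in\widehat K^\times$, the CM point $[x_K,tg_m]$ and the vector $v_m$ give a class $\kappa_m(t)\in H^1(\widetilde K,T)$. It depends only on the image of $t$ in $\cG_m$, and $G_K$ acts on these classes by translating $t$. The operator $l^rT_l$ gives the relation
\begin{equation}\label{norm}
\sum_{a\in\ker(\cG_m\to\cG_{m-1})}\kappa_m(ta)=a_l(f)\kappa_{m-1}(t)-l^{2r}\kappa_{m-2}(t)\qquad(m\ge2).
\end{equation}
For a character $\chi$ of conductor $l^m$ put $\kappa(\chi)=\sum_{t\in\cG_m}\chi(t)\kappa_m(t)$. The class of the Heegner cycle in its fibre is a non-zero multiple of $v_0$ \cite[\S3.3]{Wa}. Hence $\kappa(1)$ is, in $H^1(\widetilde K,V)$, a non-zero multiple of the restriction of $\kappa$.

Let $\Omega$ be the kernel of $\rho$ on $G_{\widetilde K}$.

\begin{lemma}\label{image}
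We have $\rho(G_K)=\rho(G_\QQ)$, and the group $\Gal(\widetilde K\cap K(T)/K)$ is finite and killed by $2$. The group $\rho(G_{\widetilde K})$ acts absolutely irreducibly and contains a scalar different from $1$. Consequently $H^1(\widetilde K,T)$ has finite torsion, and the maps $H^1(K,V)\to H^1(\widetilde K,V)\to\Hom(\Omega,V)$ are injective.
\end{lemma}
\begin{proof}
The field $K$ is ramified at a prime not dividing $Nl$, so it is linearly disjoint from $\QQ(T)$. Thus $\Gal(K/\QQ)$ acts on $\Gal(\widetilde K\cap K(T)/K)$ both trivially and by inversion. This group is finitely generated, hence finite, and $\rho(G_{\widetilde K})$ is open in $\rho(G_\QQ)$.

If $f$ has no complex multiplication, the next assertion follows from the open image theorem \cite{Ri}. Otherwise the CM field is ramified at a prime dividing $N$, so it is not contained in $\widetilde K$. The assertion then follows by writing $V$ as an induced representation. The last statements follow from inflation--restriction and Sah's lemma.
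\end{proof}

\subsection{Reduction at inert primes}
Let $B$ be a definite quaternion algebra split at $l$, with an Eichler order $R\supset\cO_K$ maximal at $l$. For an $\cO$-module $A$, let $S^B_k(R,A)$ be the module of functions
\[
\phi:B^\times\backslash\widehat B^\times/\widehat\QQ^\times\to\Hom(L_r,A),\qquad\phi(bu)(P)=\phi(b)(u_lP)\quad(u\in\widehat R^\times).
\]
For $\chi$ of conductor $l^m$, the corresponding value of the theta element is
\[
\Theta(\phi,\chi)=\sum_{t\in\cG_m}\chi(t)\,\phi(tg_m)(v_m).
\]

Fix a prime $q_0\equiv1\bmod 8l$ not dividing $NdD_K$, and put $\eta=T_{q_0}-q_0-1$. Its eigenvalue $\eta(f)$ on $f$ is non-zero.

\begin{lemma}\label{eis}
Let $\phi$ be a locally constant function on $B^\times\backslash\widehat B^\times/\widehat\QQ^\times$ with values in an abelian group. Suppose it is invariant away from $l$ under the units of an Eichler order that is maximal and split at $q_0$. Then $\eta\phi=0$ in each of the following cases:
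\begin{enumerate}
\item $\phi$ factors through the reduced norm;
\item for some $q\neq l$ at which the order is maximal and split, $\phi+\gamma\phi=0$, where $\gamma\in B_q^\times$ moves the fixed vertex of the tree to a neighbour.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), $\phi$ factors through $\ZZ_l^\times/\ZZ_l^{\times2}$, in which $q_0$ is trivial. In case (2), $\phi$ is invariant under the stabilizers of two adjacent vertices, hence under $\SL_2(\QQ_q)$. Strong approximation reduces this to (1).
\end{proof}

Let $p\nmid Ndlq_0$ be inert in $K$, and suppose that $\Fr_p$ acts on $T/l^n$ as $c$. In particular $p\equiv-1\bmod l^n$. Let $B$ have discriminant $pN^-$, and let $R$ have level $N^+$.

We recall the description of the supersingular locus of $\mathfrak X_{\overline\FF_p}$; see \cite[\S3.1]{CV} and \cite[\S2.3]{Wa}. It is the Shimura set of $B$, compatibly with $\cL$ and with the Hecke action away from $p$. Frobenius acts as a uniformizer $\Pi$ of $B_p$. For suitable identifications, the point $[x_K,tg_m]$ reduces to $tg_m$. As the centre acts trivially, the supersingular points and their stalks are rational over $\FF_{p^2}$.

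We may therefore pull $\fz$ back to the supersingular points and evaluate at $\Fr_p^2$. This defines a form $\Phi_p\in S_k^B(R,T/l^n)$. It has the eigenvalues of $f$ for $l^rT_l$ and for $T_q$, $q\nmid Ndlp$, and it satisfies
\begin{equation}\label{recip}
\Pi\Phi_p=c\,\Phi_p,\qquad\Theta(\Phi_p,\chi)=\kappa(\chi)(\Fr_p^2),\qquad\Phi_p(tg_m)(v_m)=\kappa_m(t)(\Fr_p^2).
\end{equation}
This is the form of the second reciprocity law that we need. Only a weak form of Ihara's lemma is required, and at these primes it has a short proof, based on the gluing argument of \cite{Ih}.

\begin{lemma}\label{ihara}
There is a constant $C$, independent of $p$ and $n$, such that $l^a\Phi_p=0$ implies $a\ge n-C$.
\end{lemma}
\begin{proof}
Let $Z\to\mathfrak X$ be the torsor representing $\fz'=l^a\fz\bmod l^n$. By hypothesis, the square of Frobenius acts trivially on the fibres of $Z$ over the supersingular points.

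The special fibre of $\mathfrak X_0(p)$ consists of two copies of $\mathfrak X_{\FF_p}$ crossing at the supersingular points. The degeneracy maps $(\pi_1,\pi_2)$ restrict to $(\mathrm{id},\mathrm{Frob})$ on one copy and to $(\mathrm{Frob},\mathrm{id})$ on the other. The Frobenius of $Z$ gives an isomorphism $\pi_1^*Z\to\pi_2^*Z$ on the first copy, and its inverse gives one on the second. By hypothesis they agree at the crossings. Both are semilinear for the action of $c$ on $T/l^n$.

Therefore $\pi_2^*\fz'=c\,\pi_1^*\fz'$ on the geometric special fibre. By specialization the same holds on $X_0(p)_{\overline\QQ}$; the cusps cause no difficulty, as they form an \'etale divisor in the smooth locus.

Both classes are $G_\QQ$-invariant, so the identity remains true with $c$ replaced by any conjugate $\gamma c\gamma^{-1}$. The elements $\rho(c)-\rho(\gamma c\gamma^{-1})$ generate a non-zero two-sided ideal of $\cO[\rho(G_\QQ)]$. It contains a power $l^{C_1}$, because $V$ is absolutely irreducible. Thus $l^{C_1}\fz'$ dies in a congruence cover of $X_{\overline\QQ}$.

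The classes in $H^1(X_{\overline\QQ},\mathcal Hom(\cL,V/T))$ that die in some congruence cover form a finite group. Indeed, on each component they are inflated from the congruence completion of the fundamental group. That completion is topologically finitely generated and has no continuous $H^1$ with values in $\Hom(L_r,V)$. So $l^{a+C_1-n}\fz$ lies in a fixed finite group. Since $\fz$ is geometrically non-torsion, the lemma follows.
\end{proof}

\subsection{Non-vanishing in the anticyclotomic tower}
We use the following theorem of Cornut--Vatsal \cite[Corollary 2.10]{CV}. Let $\mathfrak R\subset\widehat K^\times$ be a finite set whose elements are distinct modulo $K^\times\widehat\QQ^\times\widehat K^{(l)\times}$. Let $U\subset\widehat B^\times$ and $U_K\subset\widehat K^\times$ be compact open subgroups. Then for large $m$ the image of
\[
U_K\to(B^\times\backslash\widehat B^\times/U)^{\mathfrak R},\qquad t\mapsto(t\delta g_m)_{\delta\in\mathfrak R},
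\]
is a union of fibres of the map given by the reduced norm in each coordinate.

\begin{proposition}\label{tower}
There is a finite order character $\chi_1$ of $\Gamma^-$ with $\chi_1^2\neq1$ such that $\kappa(\chi_1)$ is not torsion.
\end{proposition}
\begin{proof}
Otherwise there is $m_0\geq1$ such that $\kappa(\chi)$ is torsion for all characters $\chi$ of $\Gamma^-$ of conductor greater than $l^{m_0}$. For $m>m_0$, the function $t\mapsto\sum_{\delta\in\Delta}\kappa_m(t\delta)$ is then invariant modulo torsion under $\ker(\cG\to\cG_{m-1})$. By \eqref{norm} and induction, it is invariant modulo torsion under the fixed group $\cG^0=\ker(\cG\to\cG_{m_0})$.

Let $l^{C_2}$ kill the torsion of $H^1(\widetilde K,T)$. Take $p$ and $n$ as above and put $\phi(b)=l^{C_2}\Phi_p(b)(z_2^{2r})$. By \eqref{recip}, for all large $m$ the function $t\mapsto\sum_{\delta\in\Delta}\phi(t\delta g_m)$ is constant on $\cG^0$.

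Let $\Delta_1\subset\Delta$ be generated by the uniformizers $\varpi_q\in K_q$ for $q\mid D_K$. If an id\`ele with trivial $l$-component has finite order in $\cG$, then a power of its ideal is rational, so its class lies in $\Delta_1$. Hence a set $\mathfrak R$ of representatives of $\Delta/\Delta_1$ satisfies the hypothesis of Cornut--Vatsal.

Put $\phi_1=\prod_{q\mid D_K}(1+\varpi_q)\phi$. Then $\sum_{\delta\in\mathfrak R}\phi_1(t\delta g_m)$ is constant on $\cG^0$. Varying one coordinate, we find that $\phi_1$ is constant on one fibre of the reduced norm. Right translation by $\diag(a,1)$, for $a\in\ZZ_l^\times$, multiplies $\phi_1$ by $a^r$ and permutes the fibres transitively. So $\phi_1$ factors through the reduced norm.

Apply Lemma \ref{eis}(1) once, and Lemma \ref{eis}(2) once for each $q\mid D_K$. We find that a fixed power of $\eta(f)$ kills $\phi$. The $\GL_2(\ZZ_l)$-translates of $z_2^{2r}$ span a submodule of finite index in $L_r$. Thus $\Phi_p$ is killed by a power of $l$ independent of $p$ and $n$. For large $n$ this contradicts Lemma \ref{ihara}.
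\end{proof}

\section{Arithmetic level raising to characteristic zero}

In this section $s\in\Sel(K,V)$ is a non-zero class with $s^c=\nu s$, where $\nu=\pm1$. For each sign we fix a non-zero linear form $\pr_\pm:T\to\cO$ with $\pr_\pm\circ c=\pm\pr_\pm$. We also fix a finite set of primes $S_0$, containing those dividing $2NdlD_K$, such that inverting $S_0\smallsetminus\{l\}$ makes $\cO_K$ principal.

\subsection{Sequences of primes}
Fix a non-principal ultrafilter on the positive integers. Limits in $n$, and the phrase ``for almost all $n$'', refer to it.

Let $\bQ$ be a finite set of sequences $\bq=(q_n)$ of primes tending to infinity, and let $Q_n$ be the set (or the product) of their $n$-th terms. Let $F$ be $\QQ$ or $K$. For a lattice $\Lambda$ in a representation $W$ unramified outside $S_0$, put
\[
H^1_\bQ(F,W)=E\otimes\varprojlim_m\ \lim_n H^1(G_{F,S_0\cup Q_n},\Lambda/l^m),
\]
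where the inner limit is the ultraproduct. For fixed $m$ these groups have bounded order. Hence local duality and the Poitou--Tate sequence pass to the limit; see \cite[\S2]{Sw}. A class is represented by a cocycle on the ultrapower of $G_F$. The classes unramified at every $\bq\in\bQ$ form $H^1(G_{F,S_0},W)$.

Suppose that $\Fr_{q_n}$ acts on $T$ as $c$ in the limit, and that $W$ is $V$, $\ad V$ or $\ad V(1)$. Write $W^\pm$ for the eigenspaces of $c$. A local class $h$ over $\QQ_\bq$ has an unramified part $h^\ur\in W^+$, the projection of $h(\Fr_\bq)$. It also has a residue $\partial h\in W^-$, its value on a generator of tame inertia. These identify the local cohomology with $W^+\oplus W^-$, and the Tate pairing pairs unramified parts with residues.

\subsection{The choice of the primes}

\begin{lemma}\label{tau}
There is $\tau\in c\,\Omega$ with $\pr_\nu s(\tau^2)\neq0$ and $\pr_\nu\kappa(\chi_1)(\tau^2)\ne0$.
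\end{lemma}
\begin{proof}
For $h\in H^1(\widetilde K,V)$ and $\gamma\in\Omega$ we have $\pr_\nu h((c\gamma)^2)=\pr_\nu(h+\nu h^c)(\gamma)$. The class $h+\nu h^c$ is non-zero for $h=s$. It is also non-zero for $h=\kappa(\chi_1)$, because then $h$ and $h^c$ lie in different eigenspaces for $G_K$. By Lemma \ref{image} its values on $\Omega$ span $V$. So the two conditions exclude two proper subgroups of $\Omega$, and these cannot cover $\Omega$.
\end{proof}

Choose primes $\bp=(p_n)$ such that $\Fr_{p_n}\to\tau$ in $G_{\QQ,S_0}$ and $\Fr_{p_n}$ acts as $c$ on $T/l^n$. We may take them inert in $K$. We attach to $\bp$ the sign $\nu_\bp=\nu$.

A \emph{split companion} is a sequence $\bp'=(p_n')$ of primes split in $K$ such that $\Fr_{p_n'}$ acts as $c$ on $T/l^n$ and $\chi_1(\Fr_{p_n'})\ne-1$. We attach to it the sign $\nu_{\bp'}=-1$.

Let $N_\pm\in\ad V$ be a non-zero nilpotent element with image $V^{\mp}$. We say that a class $h$ with values in $\ad V$ is \emph{Steinberg} at $\bq$ if $h^\ur=0$ and $\partial h\in EN_{\nu_\bq}$ at $\bq$.

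\begin{proposition}\label{rigid}
For $\bQ=\{\bp\}$, or for $\bQ=\{\bp,\bp'\}$ with a suitable split companion $\bp'$, there is no non-zero class in $H^1_\bQ(\QQ,\ad V)$ that is crystalline at $l$ and Steinberg at each member of $\bQ$.
\end{proposition}
\begin{proof}
Put $W=\ad V$. Newton and Thorne \cite[Theorem 5.4]{NT} prove that $\Sel(\QQ,W)=0$, unless possibly $f$ has complex multiplication by a subfield of $\QQ(\mu_{l^\infty})$. That case is excluded by $l\nmid N$. The Euler characteristic formula then gives $\Sel(\QQ,W(1))=0$. By purity, the Bloch--Kato condition for $W$ is vacuous at the primes of $S_0\smallsetminus\{l\}$.

By Poitou--Tate duality, a class for $W$ or $W(1)$ satisfying the Bloch--Kato conditions at $S_0$ is determined by its residues at $\bQ$, and these can be prescribed arbitrarily. Let $h_\bq$ be the class for $W$ ramified only at $\bq$, with residue $N_{\nu_\bq}$. Let $h_\bp^*$ be the class for $W(1)$ ramified only at $\bp$, with residue $\rho(c)$. Put
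\[
a(\bq,\bq')=\tr\bigl(\rho(c)\,h_\bq(\Fr_{\bq'})\bigr).
\]
Since $W^+=E\rho(c)$, we must make the matrix $(a(\bq,\bq'))_{\bq,\bq'\in\bQ}$ invertible. If $a(\bp,\bp)\neq0$, take $\bQ=\{\bp\}$.

Otherwise it suffices to find $\bp'$ with $a(\bp,\bp')\ne0$ and $a(\bp',\bp)\neq0$. By global reciprocity for $h_{\bp'}\cup h_\bp^*$, the second condition is equivalent to $\tr(N_-h_\bp^*(\Fr_{\bp'}))\neq0$.

By Lemma \ref{image}, $\chi_1$ is non-trivial on $G_{K(T)}$. So there is $c'\in G_K$ with $\rho(c')=\rho(c)$ and $\chi_1(c')\neq-1$. By Chebotarev's theorem we can take $\Fr_{\bp'}$ to act on all the data as $c'\gamma$, for any $\gamma$ in the ultrapower $\boldsymbol\Omega$ of $\Omega$. The two quantities are affine functions of $\gamma$. Up to sign their linear parts are
\[
\tr(\rho(c)h_\bp(\gamma))\quad\text{and}\quad\tr(N_-h_\bp^*(\gamma)).
\]

The span of $h_\bp(\boldsymbol\Omega)$ is $G_\QQ$-stable and contains $N_\nu$. The span of $h^*_\bp(\boldsymbol\Omega)$ is $G_\QQ$-stable and contains $\rho(c)$. So if one linear part vanished, all conjugates of some $N_\pm$ would be orthogonal to $\rho(c)$. Then $G_\QQ$ would permute the two eigenlines of $c$, and $V$ would be induced from a real quadratic field. This is impossible, as its Hodge--Tate weights are distinct.

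Choose $\gamma$ at which both linear parts are non-zero. A suitable power of $\gamma$ makes both affine functions non-zero.
\end{proof}

We fix $\bQ$ as in the proposition.

\subsection{Lifting the eigenforms}

\begin{lemma}\label{hensel}
For every $a\geq0$ there is a constant $C$ with the following property. Let $A$ be a finite flat $\cO$-algebra and $\pi:A\to\cO/l^m$ an $\cO$-algebra homomorphism with $m>C+a$. Suppose that the Fitting ideal of $\Omega_{A/\cO}\otimes_\pi\cO/l^m$ contains $l^a$. Then there is an idempotent $e\in l^{-a}A$ with $eA=\cO e$ and $\pi(l^ae)\equiv l^a\bmod l^{m-C}$.
\end{lemma}
\begin{proof}
Let $J$ be the kernel of $A\otimes A\to A$. Its Fitting ideal annihilates $J$ and maps onto the Fitting ideal of $J/J^2=\Omega_{A/\cO}$. Applying $\pi\otimes1$ to a suitable element of it gives $y\in A$ with $\pi(y)=l^a$ and $xy\equiv\pi(x)y\bmod l^m$ for all $x\in A$.

Thus $y/l^a$ is idempotent modulo $l^{m-2a}A$. Newton's iteration gives an idempotent $e\equiv y/l^a\bmod l^{m-3a}A$. We have $xe\equiv\pi(x)e\bmod l^{m-3a}A$. Multiply this congruence by $e$ and apply Nakayama's lemma.
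\end{proof}

\begin{theorem}\label{lift}
For almost all $n$ there is a newform $g_n$ of weight $k$ and level $NQ_n$, with coefficients in $\cO$, and an $\cO$-valued eigenform $\phi_n$ attached to it on the definite algebra of discriminant $p_nN^-$, with the following properties.
\begin{enumerate}
\item $V_{g_n}$ has a model $\rho_n$ on $T$ such that $\rho_n\to\rho$ uniformly on $G_\QQ$. Moreover $a_l(g_n)\to a_l(f)$.
\item For $\bq\in\bQ$, the representation $V_{g_n}$ is Steinberg at $q_n$, and $\Fr_{q_n}$ acts by $\nu_\bq$ on its unramified quotient.
\item For $\chi\in\{1,\chi_1\}$, the limit of $\Theta(\phi_n,\chi)$ is a non-zero constant times $\pr_\nu\kappa(\chi)(\tau^2)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We treat $\bQ=\{\bp,\bp'\}$. In the other case one omits everything that concerns $p'$. We write $p=p_n$ and $p'=p'_n$.

\emph{Step 1: an approximate eigenform.} Let $\varpi\in K_{p'}^\times$ be a uniformizer at one prime above $p'$, and put $R_1=R\cap\varpi R\varpi^{-1}$. Let $\mathsf w$ be the Atkin--Lehner involution at $p'$, and let $\mathrm{Tr}$ be the trace from level $R_1$ to level $R$. Let $\mathbb M_n\subset S_k^B(R_1,\cO)$ be the module of cuspidal forms on which $\Pi=\nu$, $\mathsf w=1$ and $\mathrm{Tr}=0$. Its eigenforms satisfy (2).

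The stabilizers in the Shimura sets have order dividing $12$. Hence $12\,\pr_\nu\Phi_p$ lifts to a form $\phi\in S^B_k(R,\cO)$. We have
\[
\mathrm{Tr}(1+\mathsf w)\phi=(p'+1+T_{p'})\phi\equiv0\bmod l^n.
\]

The cokernel of $\mathrm{Tr}(1+\mathsf w):S_k^B(R_1,\cO)\to S_k^B(R,\cO)$ is killed by $12\eta$. To see this, evaluate a character of the cokernel on the forms obtained by summing delta functions over stabilizers. These forms span a submodule containing $12S_k^B(R,\cO)$, and the resulting functions on $\widehat B^\times$ satisfy Lemma \ref{eis}(2).

So $12\eta(1+\mathsf w)\phi$ is congruent modulo $l^n$ to a form with $\mathsf w=1$ and trace zero. Applying $\eta(1+\nu\Pi)$ gives $\tilde\phi_n\in\mathbb M_n$ with
\[
\tilde\phi_n\equiv C_0(1+\varpi)\pr_\nu\Phi_p\bmod l^n,
\]
where $C_0\ne0$ is independent of $n$. The operator $1+\varpi$ multiplies $\Theta(\cdot,\chi)$ by $1+\chi(\varpi)^{-1}$, which is non-zero for $\chi\in\{1,\chi_1\}$. By \eqref{recip}, the forms $\tilde\phi_n$ satisfy (3). By Lemma \ref{tau}, they are therefore divisible only by a bounded power of $l$.

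Let $\TT_n$ be the algebra generated by the $T_q$, $q\nmid NQ_ndl$, acting on $\mathbb M_n$. It is reduced and finite flat over $\cO$. The eigenvalues of $f$ define homomorphisms $\pi_n:\TT_n\to\cO/l^{n-O(1)}$. We replace $\TT_n$ by the local factor through which $\pi_n$ factors, and $\tilde\phi_n$ by its corresponding component. This factor is a quotient of a pseudodeformation ring of $G_{\QQ,S_0\cup Q_n}$. Since $|Q_n|\le2$, it has a bounded number of generators \cite[\S2]{NT}.

\emph{Step 2: the modules $\Omega_{\TT_n/\cO}\otimes_{\pi_n}\cO/l^{n-O(1)}$ have bounded exponent.} If not, there are surjective derivations $\TT_n\to\cO/l^{m_n}$ with $m_n\to\infty$. Their limit is a homomorphism from the ultraproduct $\mathbf T$ of the $\TT_n$ to the dual numbers $\cO[\varepsilon]$, and its image is not contained in $\cO$.

Let $A_n$ be the $\TT_n$-algebra generated by $G_\QQ$ in the sum of the Galois representations attached to $\TT_n$. Let $\mathbf A$ be the ultraproduct of the $A_n$. Choose $\sigma_1,\dots,\sigma_4\in G_\QQ$ whose images span $\mathrm{End}(V)$. The discriminant $\det(\tr\sigma_i\sigma_j)\in\mathbf T$ becomes a unit in $E[\varepsilon]$. Hence $\mathbf A\otimes_{\mathbf T}E[\varepsilon]$ is free on the $\sigma_i$, and is isomorphic to $\mathrm M_2(E[\varepsilon])$.

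We obtain a representation $\rho_\varepsilon=(1+\varepsilon h)\rho$ whose entries are fixed linear combinations of the functions $x\mapsto\tr(x\sigma_j)$. Thus $h$ defines a class in $H^1_\bQ(\QQ,\ad V)$. It is non-zero, because the trace deforms non-trivially.

The image $\Lambda$ of $\mathbf A$ in $\mathrm M_2(E[\varepsilon])$ is a lattice. For each $m$, the $G_{\QQ_l}$-module $\Lambda/l^m$ is a quotient of $A_n$ for almost all $n$. Now $A_n$ is a lattice in a crystalline representation with weights $-r$ and $r+1$. Liu's theorem \cite{Liu} says that a representation is crystalline if all its finite quotients are subquotients of lattices in crystalline representations of bounded weights. So $h$ is crystalline at $l$.

Let $\bq\in\bQ$, and let $u$ be the unramified character sending Frobenius to $\nu_\bq$. For $\sigma,\sigma'$ in the decomposition group at $q_n$, the identity
\[
(\sigma-u\epsilon(\sigma))(\sigma'-u(\sigma'))=0
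\]
holds in $A_n$, and hence for $\rho_\varepsilon$. Taking $\sigma=\sigma'=\Fr_\bq$ gives $h^\ur=0$. Taking $\sigma=\Fr_\bq$ and $\sigma'$ in inertia gives $\partial h\in EN_{\nu_\bq}$. This contradicts Proposition \ref{rigid}.

\emph{Step 3: conclusion.} By Steps 1 and 2, Lemma \ref{hensel} applies with $a$ independent of $n$. The form $\phi_n=l^ae\tilde\phi_n$ is an eigenform, and it is congruent to $l^a\tilde\phi_n$ modulo $l^{n-O(1)}$. Let $g_n$ be the corresponding newform. Then (2) and (3) hold, $a_l(g_n)\to a_l(f)$, and the traces of $V_{g_n}$ converge uniformly to those of $V$. Since $V$ is absolutely irreducible, this gives (1).

The level of $g_n$ divides $NQ_n$ and is divisible by $N^-Q_n$. At a prime dividing $N^+$, and for almost all $n$, the representations $\rho_n$ and $\rho$ are isomorphic on wild inertia, and the inertia invariants of $\rho_n$ have dimension at most that for $\rho$. So the conductor of $\rho_n$ is at least that of $\rho$, and the level is exactly $NQ_n$.
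\end{proof}

\section{Theta elements and Selmer groups}

In this section $M=M^+M^-$ is prime to $lD_K$. The primes dividing $M^+$ split in $K$ and those dividing $M^-$ are inert. The algebra $B$ is definite of discriminant $M^-$, and $R\supset\cO_K$ has level $M^+$. We fix a newform $g$ of level $M$ and weight $2r+2$, where now $r\geq0$ is arbitrary, and an eigenform $\phi\in S^B_{2r+2}(R,E)$ attached to it.

\subsection{The anticyclotomic $l$-adic $L$-function}
Let $\alpha$ be a root of $Y^2-a_l(g)Y+l^{2r+1}$ with $v(\alpha)<2r+1$, and put $\alpha_0=\alpha/l^r$. Define a character $\mu$ of $\QQ_l^\times$ by $\mu(l)=\alpha$ and $\mu(a)=a^r$ for units $a$. The bound on the slope gives an exact sequence over $\QQ_l$:
\begin{equation}\label{tri}
0\to\cR(\mu\epsilon)\to D(V_g)\to\cR(\mu^{-1})\to0.
\end{equation}

Let $\cI_\mu$ be the space of locally analytic functions $F$ on $K_l\smallsetminus\{0\}$ with $F(az)=\mu(a)^2F(z)$ for $a\in\QQ_l^\times$. The group $\GL_2(\QQ_l)$ acts by $(\gamma F)(z)=\mu(\det\gamma)F(\gamma^{-1}z)$. Such a function is determined by its values on primitive vectors, and in this way $L_r\subset\cI_\mu$.

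The locally algebraic vectors form the irreducible representation $L_r\otimes\pi_{g,l}$, where $\pi_{g,l}$ is realized as the smooth induction attached to $\alpha_0$. We write $\mathbf 1$ for its spherical vector. The form $\phi$ extends uniquely to a map
\[
\phi:B^\times\backslash\widehat B^\times\to\cI_\mu^*,\qquad\phi(b\gamma)(F)=\phi(b)(\gamma F)\quad(\gamma\in\GL_2(\QQ_l)).
\]
On locally algebraic vectors this is Frobenius reciprocity. The extension to $\cI_\mu$ is the theorem of Amice--V\'elu and Vishik.

Let $\mathcal X$ be the open disc of characters of $\Gamma^-$. For $\chi\in\mathcal X$ define a character of $K_l^\times$ by $\omega(z)=\mu(\Nm z)\chi_l(z)$. For $x\in R_l$ let $F_x\in\cI_\mu$ be given on primitive vectors by
\[
F_x(z)=\begin{cases}\omega(xz)&\text{if }xz\in\cO_{K,l}^\times,\\0&\text{otherwise.}\end{cases}
\]
We put
\[
\sL(\phi,\chi)=\sum_{t\in\cG_0}\chi(t)\,\phi(t)(F_1).
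\]

\begin{lemma}\label{Lfun}
The function $\sL(\phi,\cdot)$ is analytic on $\mathcal X$.
\begin{enumerate}
\item If $\phi$ is $\cO$-valued, then on each closed subdisc $\sL(\phi,\cdot)$ is bounded by a constant depending only on the disc, $r$, $v(\alpha)$ and $v(\alpha_0^2-1)$.
\item If $\chi$ has finite order, then $\sL(\phi,\chi)=c_\chi(\alpha_0)\Theta(\phi,\chi)$. Here $c_\chi$ is a rational function independent of $g$ and $M$, with no zeros or poles in $\mathbb A^1\smallsetminus\{0,\pm1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
On primitive vectors, the indicator function of $\{z_2\in\ZZ_l^\times\}$ equals
\begin{equation}\label{stab}
(\alpha_0-\alpha_0^{-1})^{-1}\bigl(\alpha_0\mathbf 1-\diag(l^{-1},1)\mathbf 1\bigr).
\end{equation}
This bounds $\phi(b)$ on polynomials supported on that set. Translating by $\left(\begin{smallmatrix}l^m&u\\0&1\end{smallmatrix}\right)$ bounds the moments of degree at most $2r$ on discs of radius $l^{-m}$ by a constant times $|\alpha|^{-m}$. The Amice--V\'elu estimate gives the same bound for all moments, with a constant depending only on the stated data. This proves analyticity and (1).

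For $\chi=1$ and $l$ inert we have $F_1=v_0\mathbf 1$, so $c_1=1$. For $l$ split, apply \eqref{stab} to both coordinates in a basis diagonalizing $K_l$. This gives $c_1=(\alpha_0-1)/(\alpha_0+1)$.

Let $\chi$ have conductor $l^m>1$. On primitive vectors $g_m\mathbf 1=\alpha_0^{2\min(v(z_1),m)-m}$. This is $\alpha_0^m(1-\alpha_0^{-2})$ times the indicator function of $\{v(z_1)\geq m\}$, plus a function invariant under the units of the order of conductor $l^{m-1}$. The second term does not contribute to $\Theta(\phi,\chi)$. So $c_\chi$ is a non-zero constant times $\alpha_0^{-m}(1-\alpha_0^{-2})^{-1}$.
\end{proof}

\begin{lemma}\label{family}
There is a connected smooth affinoid curve $\mathcal U$, of degree at most two over a disc in weight space, carrying an analytic family $(\mu_u,\phi_u)$ that specializes to $(\mu,\phi)$ at one point. The points of large integral weight accumulate there. They come from newforms of level $M$ with the same slope as $\alpha$, and with the same local signs as $g$ at the primes exactly dividing $M$.
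\end{lemma}
\begin{proof}
This is the construction of the eigencurve of $B$ \cite{Bu}. By classicality and multiplicity one, the generalized eigenspace of $(g,\alpha)$ has dimension at most two and the eigenspace has dimension one. Normalize a local component through this point, and take a generator of the invertible module of eigenvectors. After shrinking, the conductors and signs are constant, by the argument of Step 3 above.
\end{proof}

\subsection{Statement of the theorem}
Let $S$ be a finite set of primes not containing $l$. We assume that it contains all other prime factors of $2MD_K$ and that $\cO_K[1/S]$ is principal. Put $V_\chi=V_g|_{G_K}\otimes\chi$.

For $w\mid l$, let $\Sigma_w$ be the set of characters $\prod_\sigma\sigma^{n_\sigma}$ of $K_w^\times$ with all $n_\sigma\ge0$, where $\sigma$ runs over the embeddings of $K_w$. We use two facts from \cite[Proposition 6.2.8, Theorem 4.4.5]{KPX}, valid also over $\QQ_l$.
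\begin{enumerate}
\item[(R1)] $\Hom(\cR(\delta),\cR(\delta'))\neq0$ if and only if $\delta/\delta'\in\Sigma_w$.
\item[(R2)] In a rigid family of Galois representations $\varrho$ and characters $\delta$, the condition $\Hom(\cR(\delta),D(\varrho))\ne0$ is Zariski closed.
\end{enumerate}
Applied to a framed deformation space, (R2) shows that the condition passes to limits of convergent sequences.

We call $(g,\alpha,\chi)$ \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] For each $w$ above $S$, either $H^0(K_w,V_\chi)=0$ or $\Hom_{G_{K_w}}(V_\chi,\epsilon)=0$.
\item[(G2)] For each split $w$ above $S$, $\Hom_{G_{K_w}}(V_\chi,\epsilon^2)=0$.
\item[(G3)] For each $w\mid l$, none of $\mu\chi_w^{\pm1}$, $\mu^2$, $\mu^2\epsilon$ lies in $\Sigma_w$.
\end{enumerate}

\begin{theorem}\label{selmer}
Suppose that $(g,\alpha,\chi)$ is generic and $\sL(\phi,\chi)=0$. Then there is a non-zero class $\fs\in H^1(K,V_\chi)$, unramified outside $S\cup\{l\}$, such that:
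\begin{enumerate}
\item $\fs$ is trivial at every $w$ above $S$ for which $H^0(K_w,V_\chi)=0$;
\item for $w\mid l$, the image of $\fs$ in $H^1(K_w,\cR(\mu^{-1}\chi_w))$ is zero.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{Overconvergent forms on $\rU(2,2)$}
Let $\rU$ be the quasi-split unitary group in four variables for $K/\QQ$. Write $m(a)$, $a\in\GL_2(K)$, for its Siegel Levi subgroup, and $\mathrm N$ for the unipotent radical of its standard Borel subgroup. Let $I\subset\GL_2(\cO_{K,l})$ be the upper triangular Iwahori subgroup. A weight is a pair of characters of $\cO_{K,l}^\times$. For $t=m(\diag(t_1,t_2))$ contracting $\mathrm N(\ZZ_l)$ there is a Hecke operator $U_t$. On $K_v^\times$, the symbol $|\cdot|$ denotes the absolute value of the norm.

We use the following facts, for a fixed neat tame level and Iwahori level at $l$. They are proved in \cite{Br}, following \cite{AIP}, for odd split $l$, and in \cite{He} and \cite[\S6]{BP} in general.
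\begin{enumerate}
\item[(O1)] Over an affinoid family of weights there is a Banach sheaf on a strict neighbourhood of the multiplicative ordinary locus in a toroidal compactification. It is modelled on the analytic induction of the weight to $I$, and it commutes with specialization. Its sections are the overconvergent forms, and they include the classical holomorphic forms. The $U_t$ act on its \v Cech complex of projective Banach modules, compactly when $t$ is strictly contracting.
\item[(O2)] The finite slope cuspidal systems of eigenvalues are the points of an eigenvariety, equidimensional of dimension four. On each irreducible component over a component of weight space containing algebraic weights, the classical cuspidal points of very regular weight that are unramified at $l$ are Zariski dense. They are dense in a suitable open affinoid of that component.
\end{enumerate}

At the cusp given by $u\in\rU(\AA_f^{(l)})$ an overconvergent form has an expansion $\sum_\beta a(\beta,u)q^\beta$. Here $\beta$ runs over positive semi-definite Hermitian matrices, and $a(\beta,u)$ is a function on $I$ transforming by the weight under the upper triangular subgroup.

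The neighbourhood in (O1) is a finite cover of a strict neighbourhood of the ordinary locus at hyperspecial level. So each of its connected components, and each component of its boundary, meets a zero-dimensional cusp. By weak approximation for $\GL_2(K)$ these are cusps of the above form. Hence a form is determined by these expansions, and it is cuspidal if $a(\beta,u)=0$ for all singular $\beta$ and all $u$.

Consider a classical eigenform of weight $(\prod\sigma^{k_{1,\sigma}},\prod\sigma^{k_{2,\sigma}})$ on which the double coset of $t$ acts by $|t_1|^{-3/2}|t_2|^{-1/2}\xi_1(t_1)\xi_2(t_2)$. We encode its weight and eigenvalues by the characters
\begin{equation}\label{delta}
\delta_1=\xi_1|\cdot|^{1/2}\prod\sigma^{k_{1,\sigma}},\qquad\delta_2=\xi_2|\cdot|^{1/2}\prod\sigma^{k_{2,\sigma}-1}
\end{equation}
of $K_l^\times$. Up to a factor depending only on $t$, the value $\delta_1(t_1)\delta_2(t_2)$ is the eigenvalue of the $l$-adically normalized $U_t$. So $\delta_1,\delta_2$ make sense for all finite slope eigenforms, and they vary analytically.

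\subsection{A family of theta series}
Regard $B$ as a Hermitian plane over $K$, with $(x,x)=\mathrm{Nrd}(x)$. Its unitary group is
\[
\rH=\{(t,b)\in K^\times\times B^\times:\Nm t=\mathrm{Nrd}\,b\}/\QQ^\times,\qquad(t,b)x=txb^{-1}.
\]
We use the Weil representation of $\rH\times\rU$ on Schwartz functions of $x=(x_1,x_2)\in B^2$, with trivial splitting characters.

Let $\Psi$ be a Schwartz function on $\widehat B^2$ that is arbitrary at $S$ and is the indicator function of $R_v^2$ at all $v\notin S$, including $v=l$. Let $\phi'$ lie in the span of the $B_S^\times$-translates of $\phi$. We define a formal expansion $\vartheta(\phi',\chi,\Psi)$ by
\begin{equation}\label{coef}
a(\beta,u)(i)=\Nm(\det i)\int_{\rH(\QQ)\backslash\rH(\AA_f)}\ \sum_{(x,x)=\beta}(u\Psi)(h^{-1}x)\,\chi(t)\,\phi'(b)\bigl(F_{(h_l^{-1}xi)_1}\bigr)\,dh.
\end{equation}
Here $h=(t,b)$, $i\in I$, and $(\cdot)_1$ denotes the first component. For $(t,b)\in\rH(\ZZ_l)$ we have $\chi(t)\,bF_{t^{-1}xb}=F_x$. So the integrand is locally constant, and the integral is a finite sum. The expansion has weight $(\omega\Nm,\Nm)$.

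\begin{proposition}\label{oc}
For every $\chi\in\mathcal X$, the expansion $\vartheta(\phi',\chi,\Psi)$ comes from an overconvergent form. It is an eigenvector for the $U_t$, with
\[
\delta_1=\omega\epsilon,\qquad\delta_2=1.
\]
Its Hecke eigenvalues outside $S\cup\{l\}$ are those of $V_\chi\oplus1\oplus\epsilon$.
\end{proposition}
\begin{proof}
Let $\mathcal D\subset\mathcal X$ be a closed disc containing $1$ and $\chi$. Using Lemma \ref{family}, formula \eqref{coef} defines an expansion with coefficients analytic on $\mathcal U\times\mathcal D$. Call a point \emph{classical} if it has large integral weight $r'$ and $\chi_l(z)=(z/\bar z)^j$ on units, with $|j|\le r'$. These points are Zariski dense.

At a classical point, $\omega(x_1z)=(x_1z)^{r'+j}(\overline{x_1z})^{r'-j}$ on the support of $F_{x_1}$, and this is a pluriharmonic polynomial in $x$. So \eqref{coef} is the expansion of a classical holomorphic theta lift from $\rH$. Its eigenvalues outside $S\cup\{l\}$ are given by the unramified theta correspondence.

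We compute its eigenvalues at $l$. Let $\omega^{\mathrm{sm}}$ be the unramified character obtained from $\omega$ by removing its algebraic part. The local datum is the Schwartz function on $R_l^2$, with values in the smooth induction, that sends $x$ to the indicator function of $\{z:x_1z\in\cO_{K,l}^\times\}$. The theta lift depends only on its image in the $\rH(\QQ_l)$-coinvariants. By Frobenius reciprocity we compute this image by evaluating at the first basis vector $z=\theta$ and taking twisted coinvariants under the Borel subgroup of $\rH(\QQ_l)$.

Take the Fourier transform in the second columns of $x_1$ and $x_2$. Then $\rU(\QQ_l)$ acts by right translation on functions of $y=(y_1,\dots,y_4)\in K_l^4$, where $y_1=x_1\theta$. Our function becomes the indicator function of $\{y\in\cO_{K,l}^4:y_1\in\cO_{K,l}^\times\}$, which is Iwahori invariant. Taking coinvariants under the unipotent radical restricts it to the isotropic cone. There its support is $\cO_{K,l}^\times\,y^0\mathrm N(\ZZ_l)$, with $y^0=(1,0,0,0)$. Taking coinvariants under the torus turns it into the homogeneous function
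\[
y\mapsto\omega^{\mathrm{sm}}(y_1)|y_1|^{-1}\quad\text{on }K_l^\times\,y^0\mathrm N(\ZZ_l),
\]
extended by zero.

This is the standard vector supported on the open cell. The stabilizer of $y^0$ in $\mathrm N(\ZZ_l)$ is the unipotent subgroup of the middle $\rU(1,1)$, which $t$ contracts with index $|t_2|^{-1}$. So the double coset of $t$ acts by $\omega^{\mathrm{sm}}(t_1)|t_1t_2|^{-1}$. Thus $\xi_1=\omega^{\mathrm{sm}}|\cdot|^{1/2}$ and $\xi_2=|\cdot|^{-1/2}$. By \eqref{delta}, $\delta_1=\omega\epsilon$ and $\delta_2=1$.

It remains to pass to all points. Let $u_t$ be the analytic functions on $\mathcal U\times\mathcal D$ interpolating these eigenvalues. Choose $h_0$ bounding the slope of $u_t$ for a strictly contracting $t$. Locally on $\mathcal U\times\mathcal D$, the slope $\le h_0$ part of the complex in (O1) begins with a map $\partial:C^0\to C^1$ of finite projective modules. At each point its kernel is the space of forms of slope $\le h_0$.

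Consider the linear map that sends a pair $(F,a)$, with $F\in C^0$ and $a$ a scalar, to the following data: $\partial F$, the elements $(U_t-u_t)F$, and the differences between the Fourier coefficients of $F$ and those of $a\vartheta$. Since forms are determined by their expansions, this map fails to be injective at a point exactly when $\vartheta$ is there the expansion of an eigenvector as required. This locus is cut out by minors, so it is Zariski closed. It contains the classical points, hence it is everything.

The eigenvalue equations outside $S\cup\{l\}$ are linear identities among the coefficients, so they extend by density.
\end{proof}

\begin{proposition}\label{cusp}
Some $\vartheta(\phi,\chi,\Psi)$ is non-zero. If $\sL(\phi,\chi)=0$, then every $\vartheta(\phi',\chi,\Psi)$ is cuspidal.
\end{proposition}
\begin{proof}
Let $x_\infty\in R_l$ be the map $z\mapsto z_2$. The function $F_{x_\infty}$ is a non-zero locally algebraic vector. By irreducibility, $\phi(b)(F_{x_\infty})\neq0$ for some $b$. Translating by $B^\times$, by $\widehat R^{(l)\times}$ and by $\diag(\ZZ_l^\times,1)$, we may assume $\mathrm{Nrd}\,b=1$. Put $h=(1,b)$.

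Let $x$ be an $\cO_K[1/S]$-basis of the lattice in $B$ determined by $h\widehat R$ away from $S$. The vector $x_\infty$ is part of an $\cO_{K,l}$-basis of $R_l$. So, after changing $x$ by an element of $\SL_2(\cO_K)$, we may assume that $h_l^{-1}x_1$ is as close to $x_\infty$ as we wish.

Let $\beta=(x,x)$. The pairs with Gram matrix $\beta$ form a free $\rH(\QQ)$-orbit. Take $\Psi_S$ to be the indicator function of a small neighbourhood of $h_S^{-1}x$. After unfolding, only a small neighbourhood of $h$ at $S$, and the coset of $h$ modulo the stabilizer of $R_v$ at each $v\notin S$, contribute to $a(\beta,1)(1)$. This coefficient is therefore a non-zero multiple of $\phi(b)(F_{h_l^{-1}x_1})$, which is non-zero.

Now let $\beta$ be singular. As $B$ is anisotropic, the non-zero $x$ in \eqref{coef} have the form $(c_1x_0,c_2x_0)$. They form at most one orbit, with stabilizer $\{(t,x_0^{-1}tx_0)\}\cong K^\times/\QQ^\times$. The term $x=0$ contributes nothing. Unfolding writes $a(\beta,u)(i)$ as a finite linear combination of integrals
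\[
\int_{K^\times\widehat\QQ^\times\backslash\widehat K^\times}\chi(t)\,\phi''(t)(\gamma F_{a\gamma})\,dt,
\]
where $\phi''$ is a translate of $\phi$ away from $l$, $\gamma\in\GL_2(\QQ_l)$, $a\in K_l$ and $a\gamma\in R_l$.

The function $\gamma F_{a\gamma}$ is a multiple of $\omega\cdot1_O$ for a compact open subset $O$ of $K_l^\times/\QQ_l^\times$. The integral with $\omega\cdot1_O$ is an additive, translation invariant function of $O$. So it is a multiple of the integral $\sL(\phi'',\chi)$ formed with $F_1$.

Finally, $\phi''\mapsto\sL(\phi'',\chi)$ is a $\widehat K^{(l)\times}$-equivariant functional on the irreducible representation generated by $\phi$ away from $l$. Such functionals form a space of dimension at most one, and $\phi$ is a test vector. At split primes this follows from the Hecke integral of the new vector. At the other primes it is \cite{GP}, since $\chi_v=1$ there. So the functional vanishes if it vanishes on $\phi$.
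\end{proof}

Assume from now on the hypotheses of Theorem \ref{selmer}. For $v\in S$, let $P_v\subset\rU(\QQ_v)$ be the stabilizer of an isotropic line. Its Levi factor is $K_v^\times\times\rU(1,1)$. An \emph{exponent} of a representation is a character of $K_v^\times$ occurring in its normalized Jacquet module along $P_v$.

\begin{lemma}\label{exponent}
The $\rU(\QQ_S)$-module spanned by the $\vartheta(\phi',\chi,\Psi)$ has an irreducible quotient $\bigotimes_{v\in S}\Pi_v$ such that each $\Pi_v$ has the exponent $|\cdot|^{-1/2}$.
\end{lemma}
\begin{proof}
This module is non-zero and is a quotient of a finite sum of big theta lifts. By Howe duality \cite{GT,Mi}, an irreducible quotient has components $\Pi_v=\theta(\sigma_v)$. Here $\sigma_v$ is dual to a constituent of the restriction to $\rH(\QQ_v)$ of $\chi_v\otimes\pi^B_{g,v}$.

Suppose that $v$ does not split. Then $\chi_v=1$ and $\sigma_v$ is tempered. The representation $\pi^B_{g,v}$ has a non-zero $K_v^\times$-invariant functional, and $B_v^\times$ permutes the constituents transitively. So $\sigma_v$ has a non-zero functional invariant under the stabilizer of some anisotropic vector. Hence its theta lift $\sigma'_v$ to $\rU(1,1)$ is non-zero. By \cite[Theorem 4.3]{AG}, $\sigma'_v$ is tempered and $\Pi_v$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\sigma'_v$. It therefore embeds in $|\cdot|^{-1/2}\rtimes\sigma'_v$.

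Suppose that $v$ splits. By \cite{Mi}, $\Pi_v$ is a subquotient of the representation of $\GL_4(\QQ_v)$ induced from $\sigma_v^\vee\otimes1_{\GL_2}$. By \cite{Ze,BLM}, this is irreducible unless a segment of $\sigma_v^\vee$ begins at $|\cdot|^{3/2}$ or ends at $|\cdot|^{-3/2}$. These two cases are excluded by (G2) at the two places above $v$. The geometric lemma now gives the exponent.
\end{proof}

\subsection{The proof of Theorem \ref{selmer}}
At each $v\in S$ choose a sufficiently deep principal congruence subgroup $J_v$. Add to the Hecke algebra the commuting operators $[J_v\,m(\diag(a,1))\,J_v]$, for $a\in K_v^\times\cap\cO_{K,v}$. By Casselman's theory, their systems of non-zero eigenvalues correspond to exponents.

Let $\cE$ be the part of the resulting cuspidal eigenvariety where these eigenvalues are invertible. It carries the characters $\delta_1,\delta_2$ and a family of Galois pseudocharacters. We write $\rho_\be$ for the semisimple representation of $G_K$ at a point $\be$. For $w$ above $S$, it also carries the character $\xi_w$ of $K_w^\times$ given by the exponent multiplied by $|\cdot|^{1/2}$. By Propositions \ref{oc} and \ref{cusp} and Lemma \ref{exponent}, there is a point $\be_0\in\cE$ at which
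\[
\rho_{\be_0}=V_\chi\oplus1\oplus\epsilon,\qquad\delta_1\delta_2=\mu\epsilon\chi_l,\qquad\xi_w=1.
\]

\emph{Step 1: classical points.} Let $\be$ be a classical point as in (O2). By \cite{Mok} and \cite{Ca1,Ca2}, the corresponding automorphic representation is tempered and satisfies local--global compatibility at every finite place. The representation $\rho_\be$ is pure of weight $-1$ and satisfies $\rho_\be^c\cong\rho_\be^\vee(1)$. It is crystalline above $l$, and its two largest weights at $\sigma$ are $k_{1,\sigma}$ and $k_{2,\sigma}-1$.

An exponent of a tempered representation occurs in the kernel of the monodromy operator of its $L$-parameter. This is \cite{Ze} at split places and follows from \cite{Moe} at the others. Combining it with conjugate self-duality, we get, for $w$ above $S$,
\begin{equation}\label{atS}
\Hom_{W_{K_w}}(\xi_w,\rho_\be)\neq0,\qquad\Hom_{W_{K_w}}(\rho_\be,\epsilon\,(\xi_{\bar w}^{c})^{-1})\ne0,
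\end{equation}
where $W_{K_w}$ is the Weil group. For $w\mid l$, a Frobenius eigenvector in $\wedge^2D_{\mathrm{cris}}(\rho_\be)$ gives
\begin{equation}\label{atl}
\Hom\bigl(\cR(\delta_{1,w}\delta_{2,w}),D(\wedge^2\rho_\be)\bigr)\neq0.
\end{equation}

These conditions are Zariski closed in families of representations, by linear algebra and by (R2). Let $\cE_0$ be the normalization of an irreducible component through $\be_0$. Over each connected affinoid of $\cE_0$, the pseudocharacter comes from a family of representations after a proper surjective base change, and generically the fibres of this family are the $\rho_\be$; see \cite[\S7.8]{BC}. So \eqref{atS} and \eqref{atl} hold generically on the affinoid supplied by (O2). By connectedness they hold generically on every affinoid of $\cE_0$.

\emph{Step 2: the trivial character does not deform as a constituent.} The pairs $(\be,\psi)$, where $\psi$ is a character occurring in $\rho_\be$, form a rigid space finite over $\cE$. On any four-dimensional irreducible component of it over $\cE_0$, the classical points are Zariski dense. At such points $\psi$ is an algebraic Hecke character of weight $-1$, so its two Sen weights have sum $1$. This identity then holds on the whole component. Hence $(\be_0,1)$ lies on no such component.

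\emph{Step 3: a lattice.} Choose a sufficiently general germ of smooth curve in $\cE_0$ through a point above $\be_0$. After a finite cover, we get a semisimple representation over the fraction field of its local ring. By Step 2, the irreducible constituent whose reduction contains $1$ has dimension greater than one.

The residual constituents $V_\chi$, $1$ and $\epsilon$ are absolutely irreducible and distinct. By the lattice construction of Ribet (see \cite[Chapter 1]{BC}), that constituent has a lattice whose reduction has $1$ as its only irreducible quotient. Add any lattice in the complementary summand, and let $\overline\Lambda$ be the reduction of the sum. Then $\overline\Lambda$ has a quotient $A$ that is a non-split extension of $1$ by $\epsilon$ or by $V_\chi$.

The lattice spreads out to a family of representations near the base point of the curve. So Step 1 gives
\begin{gather}
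H^0(K_w,\overline\Lambda)\neq0,\qquad\Hom_{G_{K_w}}(\overline\Lambda,\epsilon)\ne0\qquad(w\text{ above }S),\label{S}\\
\Hom\bigl(\cR(\mu\epsilon\chi_w),D(\wedge^2\overline\Lambda)\bigr)\neq0\qquad(w\mid l).\label{l}
\end{gather}
If $H^0(K_w,V_\chi)=0$, then the kernel of $\overline\Lambda\to1$ has no invariants at $w$. In that case \eqref{S} shows that $A$ splits at $w$.

For $w\mid l$, the module $D(\wedge^2\overline\Lambda)$ is built from rank one modules with parameters
\[
\epsilon\chi^2,\quad\epsilon,\quad\mu\epsilon\chi,\quad\mu^{-1}\chi,\quad\mu\epsilon^2\chi,\quad\mu^{-1}\epsilon\chi.
\]
By (R1) and (G3), only the third receives a non-zero map from $\cR(\mu\epsilon\chi)$.

\emph{Step 4: $A$ is not an extension of $1$ by $\epsilon$.} Suppose it is. Then the kernel of $\overline\Lambda\to A$ is $V_\chi$.

Let $w$ lie above $S$. If $H^0(K_w,V_\chi)\neq0$, then (G1) shows that the map $\overline\Lambda\to\epsilon$ in \eqref{S} factors through $A$. So $A$ splits at $w$ in all cases.

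Let $w\mid l$. The map in \eqref{l} induces a non-zero map to the subquotient $D(V_\chi\otimes A)$. By Step 3 it lands in $\cR(\mu\epsilon\chi)\otimes D(A)$. So $H^0(K_w,A)\neq0$, and $A$ splits at $w$.

By Kummer theory the class of $A$ now lies in $\cO_K^\times\otimes E=0$. This is a contradiction.

\emph{Step 5: conclusion.} So $A$ defines a non-zero class $\fs\in H^1(K,V_\chi)$, and (1) was proved in Step 3. For $w\mid l$, the map in \eqref{l} remains non-zero in $D(\wedge^2A)$. In the exact sequence
\[
0\to\det V_\chi\to\wedge^2A\to V_\chi\to0
\]
it lifts a non-zero multiple of the inclusion $\cR(\mu\epsilon\chi)\subset D(V_\chi)$. The obstruction to such a lift is, up to sign, the image of $\fs$ in
\[
\mathrm{Ext}^1(\cR(\mu\epsilon\chi),\cR(\epsilon\chi^2))=H^1(K_w,\cR(\mu^{-1}\chi)).
\]
This proves (2).\qed

\section{Converse to the Gross--Zagier--Kolyvagin theorem}

\subsection{Selmer classes for the level raised forms}
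Suppose that $\Sel(K,V)=Es$ and, for a contradiction, that $\kappa=0$. Then $s^c=\nu s$ for some sign $\nu$. Take $\bQ$, $g_n$ and $\phi_n$ from Theorem \ref{lift}.

Let $\alpha_n$ be a root of least valuation of the Hecke polynomial of $g_n$ at $l$. We enlarge $E$ so that it contains all the $\alpha_n$. The limit $\alpha=\lim\alpha_n$ is a root for $f$ with $v(\alpha)\le r+\frac12$. By the Ramanujan bound, $(\alpha/l^r)^2\ne1$. Let $\mu$ be the character attached to $(f,\alpha)$.

By Lemma \ref{Lfun}(1), the functions $\sL(\phi_n,\cdot)$ converge uniformly on closed subdiscs to an analytic function $\sL_\infty$ on $\mathcal X$. Since $\kappa=0$, the class $\kappa(1)$ is torsion, so it vanishes on $\tau^2\in\Omega$. Lemma \ref{Lfun}(2), Theorem \ref{lift}(3) and Lemma \ref{tau} give
\[
\sL_\infty(1)=0,\qquad\sL_\infty(\chi_1)\neq0.
\]

Using Lemma \ref{family}, we now replace each $(g_n,\phi_n)$ by a classical member of its family, of weight $2r_n+2$ with $r_n>v(\alpha_n)$. We take it so close to the original that the limits are unchanged. Thus $\rho_n\to\rho$, the characters $\mu_n$ tend to $\mu$, the functions $\sL(\phi_n,\cdot)$ tend to $\sL_\infty$, and Theorem \ref{lift}(2) still holds.

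By the Weierstrass preparation theorem there are characters $\chi_n\to1$ with $\sL(\phi_n,\chi_n)=0$. All these objects are defined over extensions of $E$ of bounded degree, so we may assume that they are defined over $E$. Put $V_n=V_{g_n}\otimes\chi_n$ and $S=(S_0\smallsetminus\{l\})\cup Q_n$.

\begin{lemma}
For almost all $n$, the triple $(g_n,\alpha_n,\chi_n)$ is generic.
\end{lemma}
\begin{proof}
At $w$ above $S_0\smallsetminus\{l\}$, purity gives $H^0(K_w,V)=0$ and $\Hom_{G_{K_w}}(V,\epsilon^2)=0$. These are open conditions.

At the inert prime $p_n$, the representation $V_n$ is a non-split extension of $1$ by $\epsilon$. So it has no invariants.

At $w\mid p_n'$, it is a non-split extension of an unramified character $\psi_n$ by $\psi_n\epsilon$, where $\psi_n(\Fr_w)=-\chi_n(\Fr_w)\to-1$. Condition (G1) could fail only if $\psi_n$ were equal to both $\epsilon^{-1}$ and $\epsilon$. Condition (G2) holds because $p_n'^2\to1$.

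Let $w\mid l$. Only finitely many elements of $\Sigma_w$ have a given valuation at $l$. We have $\mu\notin\Sigma_w$, because $(\alpha/l^r)^2\neq1$. So $\mu_n\chi_n^{\pm1}\notin\Sigma_w$ for almost all $n$. If $\mu_n^2$ or $\mu_n^2\epsilon$ lay in $\Sigma_w$, we would have $v(\alpha_n)\geq r_n$, which is false.
\end{proof}

Theorem \ref{selmer} gives non-zero classes in $H^1(K,V_n)$. Scale them to integral classes $\fs_n$, for the lattice $T$, that are primitive modulo torsion. For fixed $m$, the image of $\fs_n$ in $H^1(K,T/l^m)$ generates a free $\cO/l^m$-module for almost all $n$. So these classes have a non-zero limit
\[
\fs_\infty\in H^1_\bQ(K,V).
\]

\subsection{The proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
We determine the local behaviour of $\fs_\infty$. At the places above $S_0\smallsetminus\{l\}$ there is nothing to check, since $H^1(K_w,V)=0$.

\emph{At $l$.} By Shapiro's lemma and self-duality, $\fs_n$ gives an extension
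\[
0\to\Ind_K^\QQ(\epsilon\chi_n)\to A_n\to V_{g_n}\to0.
\]
Theorem \ref{selmer}(2) says that the inclusion $\cR(\mu_n\epsilon)\subset D(V_{g_n})$ of \eqref{tri} lifts to $D(A_n)$. The restrictions of the $A_n$ to $G_{\QQ_l}$ converge to the extension $A_\infty$ defined by $\fs_\infty$. By (R2), there is a non-zero map $\cR(\mu\epsilon)\to D(A_\infty)$.

Since $\mu\notin\Sigma_w$, this map does not land in $D(\Ind\epsilon)$. The space $\Hom(\cR(\mu\epsilon),D(V))$ is a line, because weak admissibility prevents the crystalline Frobenius of $V$ from being scalar. So the inclusion in \eqref{tri} for $f$ lifts to $D(A_\infty)$. In other words, at each $w\mid l$ the class $\fs_\infty$ comes from $H^1(K_w,\cR(\mu\epsilon))$.

That space has dimension $[K_w:\QQ_l]$. Its crystalline subspace has the same dimension, since the weight $r+1$ is positive. Hence $\fs_\infty$ is crystalline at $w$.

\emph{At $\bp'$.} Let $w\mid p_n'$. If $H^0(K_w,V_n)=0$, then $\fs_n$ is rationally trivial at $w$. Otherwise $\psi_n=\epsilon^{-1}$, and $H^1(K_w,E(\psi_n))=0$. In both cases the image of $\fs_n$ in $H^1(K_w,\cO(\psi_n))$ is torsion. It is then killed by $\psi_n(\Fr_w)-1$, which tends to $-2$.

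The quotient maps $T\to\cO(\psi_n)$ converge to a non-zero multiple of $\pr_-$. So $\pr_-\fs_\infty$ vanishes on inertia at $w$. The residue of $\fs_\infty$ lies in $V^-$, and is therefore zero. Thus $\fs_\infty$ is unramified above $\bp'$.

\emph{At $\bp$.} The class $\fs_n$ is rationally trivial at $p_n$. Over $K_{p_n}$ the unramified quotient of $T$ is the trivial module $\cO$, and $H^1(K_{p_n},\cO)$ is torsion-free. So the image of $\fs_n$ there is zero. The quotient maps converge to a non-zero multiple of $\pr_\nu$. Hence the local class of $\fs_\infty$ over $K_\bp$ is a homomorphism with values in $\ker\pr_\nu=V^{-\nu}$.

Apply global reciprocity to $\fs_\infty\cup s$. By the above, only $\bp$ can contribute, so
\[
\langle\partial\fs_\infty,\,s(\tau^2)\rangle=0
\]
for the symplectic pairing on $V$. Here $\partial\fs_\infty\in V^{-\nu}$, while $s(\tau^2)\notin V^{-\nu}$ by Lemma \ref{tau}. It follows that $\partial\fs_\infty=0$.

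Thus $\fs_\infty$ lies in $\Sel(K,V)=Es$, and $\pr_\nu\fs_\infty(\tau^2)=0$. By Lemma \ref{tau} again, $\fs_\infty=0$. This contradiction proves that $\kappa\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{BFH} there is an imaginary quadratic field $K$ in which all primes dividing $Nl$ split and for which the twist $f^K$ satisfies $L(f^K,k/2)\neq0$. By Kato \cite[Theorem 14.2]{Ka}, the Selmer group of $f^K$ over $\QQ$ vanishes. Hence $\Sel(K,V)=\Sel(\QQ,V)$ has dimension one. By Theorem \ref{main}, it is spanned by the class of the trace to $\QQ$ of the Heegner cycle.

If $k=2$, the Gross--Zagier formula \cite{YZZ} gives $L'(f,1)L(f^K,1)\neq0$.
\end{proof}

\end{document}
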